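\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathcal L}
\newcommand{\h}{\mathfrak h}
\newcommand{\z}{\mathfrak z}
\newcommand{\cc}{\mathfrak c}

\begin{document}

\title{Simple Lie algebras of characteristic two. A wild family}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 17B50, 17B20}

\begin{abstract}
Over an algebraically closed field of characteristic $p>3$, Premet and Strade
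classified the finite-dimensional simple Lie algebras whose tori of maximal
dimension are all standard, and later removed the condition on tori. We prove
that for $p=2$ the classification problem is wild, even under that condition.
For each $n\ge4$ we construct simple Lie algebras of dimension
$N=2^{n-1}(2^n-1)$ in which every torus of maximal dimension has zero
centralizer. Their isomorphism classes correspond bijectively to the orbits of
$\Sp_{2n}$ on the lines of its spin module. It follows that the isomorphism
problem for simple Lie algebras of characteristic $2$ contains the isomorphism
problem for all finite-dimensional algebras, and that in dimension $N$ there are
at least $\sqrt{2N}-O(\log^2N)$ moduli.
\end{abstract}
\maketitle

\section{Introduction and preliminaries}

Throughout, $F$ is an algebraically closed field of characteristic $p>0$ and all
algebras have finite dimension. Given a simple Lie algebra $L$ over $F$, write
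$L_p$ for the $p$-envelope of $L\cong\ad L$ in $\Der L$. The largest dimension
of a torus of $L_p$ is the absolute toral rank $TR(L)$. A torus $T\subset L_p$
is {\it standard} when the derived subalgebra of its centralizer $\cc_L(T)$ acts
nilpotently on $L$.

The main theorem of \cite{PS5} says that if $p>3$ and the tori of maximal
dimension in $L_p$ are all standard, then $L$ is classical or of Cartan type.
By \cite{PS6}, dropping the hypothesis on tori adds only the Melikian algebras.
What is left is to lower the characteristic. It has long been known that a longer
list would be needed for $p=2,3$, and the question is whether such a list can be
made. We show that for $p=2$ it cannot, in the usual sense that the problem is
wild, even if the hypothesis of \cite{PS5} is retained.

From now on $p=2$ and $n\ge4$. Let $V$ be a symplectic space over $F$ with
symplectic basis $x_1,\dots,x_n,y_1,\dots,y_n$. Put
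$$A=F[x_1,\dots,x_n,y_1,\dots,y_n]/(x_i^2,\,y_i^2),\qquad
\Delta=\sum_{i=1}^n\partial_{x_i}\partial_{y_i}.$$
Then $\Delta^2=0$. Set $Z=\ker\Delta$ and $B=\Delta(A)$, and let $S$ be the
span of the $2^n$ monomials
$$s_I=\prod_{i\in I}x_i\prod_{i\notin I}y_i\qquad (I\subset\{1,\dots,n\}).$$
One has $Z=B\oplus S$ (Lemma~\ref{hom}). We make $S$ into an $\Sp(V)$-module by
identifying it with $Z/B$; this is the spin module, see \cite{Gow}. For $s\in S$
denote by $L(s)$ the space $B$ with the product
\begin{equation}\label{bracket}
[f,g]_s=\Delta\big((1+s)fg\big).
\end{equation}

\begin{theo}\label{main}
Let $s,s'$ be nonzero elements of $S$.
\begin{itemize}
\item[(i)] $L(s)$ is a simple Lie algebra of dimension $2^{n-1}(2^n-1)$.
\item[(ii)] $TR(L(s))=n$, and $\cc_{L(s)}(T)=0$ for every torus $T$ of maximal
dimension in $L(s)_p$. In particular, all these tori are standard.
\item[(iii)] $L(s)\cong L(s')$ if and only if the lines $Fs$ and $Fs'$ are
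conjugate under $\Sp(V)$.
\end{itemize}
\end{theo}

Part (iii) leads to the following two results.

\begin{theo}\label{wild}
Let $m\ge2$ and $n=9m^2+36m+40$. To every $m$-dimensional $F$-algebra $R$, with
an arbitrary bilinear product, one can attach a nonzero $s_R\in S$ in such a way
that
$$L(s_R)\cong L(s_{R'})\iff R\cong R'.$$
The structure constants of $L(s_R)$ are affine-linear functions of those of $R$.
\end{theo}

Thus a classification of the simple Lie algebras of characteristic $2$ with
standard tori would classify all Lie algebras of characteristic $2$, the
nilpotent ones included. It would also classify pairs of matrices up to
simultaneous similarity (Remark~\ref{pairs}).

\begin{theo}\label{count}
Let $n\ge7$, $N=2^{n-1}(2^n-1)$ and $\kappa=2^n-1-n(2n+1)$, so that
$\kappa=\sqrt{2N}-O(\log^2N)$.
\begin{itemize}
\item[(i)] A dense open subset of $\mathbb P(S)$ has a geometric quotient by
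$\Sp(V)$ of dimension at least $\kappa$. Its points correspond to pairwise
nonisomorphic simple Lie algebras of dimension $N$ and absolute toral rank $n$.
\item[(ii)] For every power $q$ of $2$ there are at least $q^\kappa$ absolutely
simple Lie algebras of dimension $N$ over $\F_q$, no two of which become
isomorphic over $F$.
\end{itemize}
\end{theo}

For comparison, when $p>3$ an algebra of Cartan type of dimension $N$ is
determined by a differential form in $O(\log N)$ variables, and normal forms for
these are known; see \cite{Sk}. In characteristic $2$, families depending on
parameters go back to Weisfeiler and Kac \cite{WK}. Further families and examples
can be found in \cite{Sk,GZ,KKC,BGLLS,CSS}. We know of no earlier family in which
the number of moduli grows like a power of the dimension, and of no earlier proof
of wildness. A conjecture of Dzhumadil'daev and Kostrikin, discussed for $p=2$ in
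\cite{BLLS}, proposes to obtain all simple Lie algebras by deforming certain basic
ones. The classification would then be finished by listing the nonisomorphic
deformations. Our results do not contradict the conjecture, since
\eqref{bracket} is a linear deformation of the known algebra $L(0)$. They show that
the last step is a wild problem.

The ingredients of the construction have a history. The operator $\Delta$ is the
reduction modulo $2$ of the Batalin--Vilkovisky Laplacian. Its twists by
semidensities, and the action of Hamiltonians on semidensities used in
Proposition~\ref{gauge}, come from odd symplectic geometry \cite{Kh}.
Divergence-free Poisson algebras in characteristic $2$, of which $L(0)$ is one,
are described in \cite{Le}. The closest predecessor of \eqref{bracket} is
Kochetkov's deformation of the divergence-free Buttin superalgebra over
$\mathbb C$; see \cite{CK,LS}, and \cite{BGLLS} for characteristic $2$ versions of
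superalgebras of this kind. Over $\mathbb C$ the homology of $\Delta$ is
one-dimensional. In our setting it has dimension $2^n$, as computed by Gow
\cite{Gow}. The new point is that each nonzero homology class gives a simple Lie
algebra, and that the algebra determines the class up to scalars and $\Sp(V)$.
Lemma~\ref{gadget} is a variant of the rank gadgets of \cite{FGS,GQT}.

Our proofs do not depend on the classification theory. They use only standard facts
on algebraic groups and restricted Lie algebras. The case $p=3$ is not settled
here; see Remark~\ref{open}.

\section{The algebras $\LL(\rho)$}

Write $A=\bigoplus_{d=0}^{2n}A_d$ for the grading by degree, so that $A_1=V$, and
$f(0)$ for the constant term of $f\in A$. Note that $f^2=f(0)^2$. Put
$z_i=x_iy_i$ and $\zeta=z_1\cdots z_n$. The Poisson bracket
$$\{f,g\}=\sum_i\big(\partial_{x_i}f\,\partial_{y_i}g+
\partial_{y_i}f\,\partial_{x_i}g\big)$$
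makes $A$ a Lie algebra with center $F$. On $V$ it is the symplectic form. We
write $X_f=\{f,\cdot\,\}$. The Leibniz rule gives
\begin{equation}\label{BV}
\Delta(fg)=(\Delta f)g+f\Delta g+\{f,g\}.
\end{equation}
The group $\Sp(V)$ acts on $A$ by algebra automorphisms. It commutes with $\Delta$,
because
$$\Delta(v_1\cdots v_d)=\sum_{i<j}\{v_i,v_j\}\prod_{k\ne i,j}v_k\qquad(v_k\in V).$$

\begin{lemm}\label{hom}
We have $Z=B\oplus S$ and $\dim B=2^{n-1}(2^n-1)$. In particular, $B_d=Z_d$ for
$d\ne n$.
\end{lemm}

\begin{proof}
The complex $(A,\Delta)$ is the tensor product of the $n$ complexes
$\langle x_i,y_i\rangle\oplus\langle z_i,1\rangle$. The differential vanishes on
the first summand, and the second summand is acyclic. So $A$ is the direct sum of
$S$ and an acyclic complex, whence $Z=B\oplus S$ and $2\dim B=4^n-2^n$.
\end{proof}

Call $\rho\in A$ {\it admissible} if $\rho\in Z\setminus B$ and $\rho(0)=1$.
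Denote by $\bar\rho\in S\setminus\{0\}$ the component of $\rho$ in $S$. As
$1\in B$, the element $\rho=1+s$ is admissible for each nonzero $s\in S$, and
$\bar\rho=s$.

Let $\rho$ be admissible. Then $\rho^2=1$, and we define
$$\Delta_\rho f=\rho\,\Delta(\rho f)=\Delta f+\rho\{\rho,f\}.$$
Clearly $\Delta_\rho^2=0$. Since $\Delta_\rho-\Delta$ is a derivation of $A$,
identity \eqref{BV} holds with $\Delta_\rho$ in place of $\Delta$. Applying
$\Delta_\rho$ to that identity we find that $\Delta_\rho$ is a derivation of the
Poisson bracket, that is,
\begin{equation}\label{der}
[\Delta_\rho,X_f]=X_{\Delta_\rho f}.
\end{equation}
Put
$$Z(\rho)=\ker\Delta_\rho=\rho Z,\qquad \LL(\rho)=\Delta_\rho(A)=\rho B.$$
By \eqref{BV},
\begin{equation}\label{exact}
\{f,g\}=\Delta_\rho(fg)\in\LL(\rho)\qquad\big(f,g\in Z(\rho)\big).
\end{equation}
Thus $\LL(\rho)$ is a Lie subalgebra of $A$. As $\rho\notin B$, we have
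$\LL(\rho)\cap F=0$. For $f,g\in B$, formula \eqref{exact} gives
$\{\rho f,\rho g\}=\rho\,\Delta(\rho fg)$. Hence $L(s)$ is a Lie algebra, and
multiplication by $1+s$ is an isomorphism
\begin{equation}\label{ident}
L(s)\cong\LL(1+s)\qquad(0\ne s\in S).
\end{equation}

Let $\h=A/F=\bigoplus_{d\ge1}A_d$, a graded Lie algebra whose bracket lowers the
total degree by $2$. The {\it leading term} of a nonconstant $f\in A$ is its
nonzero homogeneous component of least positive degree. We filter $L=\LL(\rho)$ by
$$L_{(d)}=L\cap\Big(F+\sum_{e\ge d}A_e\Big)\qquad(d\ge1).$$
(The index exceeds the customary one by $2$.) Then $L=L_{(1)}$, and $\gr L$ is the
subalgebra of $\h$ spanned by the leading terms of elements of $L$. We will often
use the following fact: if $0\ne f\in A_d$ and $d\ge1$, then $\{f,v\}\ne0$ in $A$
for some $v\in V$.

\begin{lemm}\label{graded}
$\gr\LL(\rho)=\big(\bigoplus_{d\ge1}B_d\big)\oplus F\bar\rho$.
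\end{lemm}

\begin{proof}
We have $\LL(\rho)+F=\rho(B+F\rho)=\rho(B\oplus F\bar\rho)$. The subspace
$B\oplus F\bar\rho$ is graded, and multiplication by $\rho$ does not change the
lowest homogeneous component of an element.
\end{proof}

In particular, the components of $\gr\LL(\rho)$ of degrees $1,2,3$ are
$V,Z_2,Z_3$.

\begin{lemm}\label{irr}
The $B_2$-module $V$ is irreducible.
\end{lemm}

\begin{proof}
Let $M$ be a submodule and $0\ne v\in M$. Given $w\in v^\perp\setminus Fv$, choose
$u\in V$ with $\{u,v\}=1$ and $\{u,w\}=0$. Then $uw\in Z_2=B_2$ and $\{uw,v\}=w$.
So $v^\perp\subset M$. Applying this to two nonproportional vectors of $M$ gives
$M=V$.
\end{proof}

Let $\int f$ denote the coefficient of $\zeta$ in $f$. The pairing $\int fg$ on
$A$ is nondegenerate. The partial derivatives are self-adjoint for it, hence so
are $\Delta$ and $\Delta_\rho$. Also, $\int\{f,g\}=0$ for all $f,g\in A$, by
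\eqref{BV}.

\begin{theo}\label{simple}
The Lie algebra $L=\LL(\rho)$ is simple.
\end{theo}

\begin{proof}
(a) For $a\in A$ and $f\in L$ put $\beta(\Delta_\rho a,f)=\int af$. As
$\Delta_\rho$ is self-adjoint, $\beta$ is a well-defined symmetric bilinear form
on $L$. It is nondegenerate because the pairing on $A$ is. By \eqref{exact},
$\beta(\{f,g\},h)=\int fgh$ for $f,g,h\in L$. So $\beta$ is invariant.

(b) Let $J$ be a nonzero ideal of $L$. Then $\gr J$ is a nonzero graded ideal of
$\gr L$. Bracketing repeatedly with $V$ shows that $\gr J\cap V\ne0$, and
Lemma~\ref{irr} gives $V\subset\gr J$. Hence $\gr J$ contains
$\{y_3,x_1x_2x_3\}=x_1x_2$.

If $J\ne L$, then the ideal $J^\perp$ is nonzero, so that $y_1\in\gr J^\perp$. By
(a), $J$ and $J^\perp$ commute. This contradicts $\{x_1x_2,y_1\}=x_2$.
\end{proof}

\begin{prop}\label{gauge}
Let $\rho,\rho'$ be admissible. If $F\bar\rho$ and $F\bar\rho'$ are conjugate under
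$\Sp(V)$, then $\LL(\rho)\cong\LL(\rho')$.
\end{prop}

\begin{proof}
(a) An element $g\in\Sp(V)$ maps $\LL(\rho)$ isomorphically onto $\LL(g\rho)$. For
$c\in F^*$ let $h_c$ act on $A_d$ as the scalar $c^d$. Then $c^{-2}h_c$ is an
automorphism of the Lie algebra $A$ taking $\LL(\rho)$ onto $\LL(h_c\rho)$, and
$\overline{h_c\rho}=c^n\bar\rho$. So we may assume that $\bar\rho=\bar\rho'$.

(b) Let $m$ be a monomial of degree $d\ge3$ and $c\in F$. We claim that
$\LL(\rho)\cong\LL(\rho_1)$, where $\rho_1=\rho+c\Delta(m\rho)$. Note that $\rho_1$
is admissible and $\bar\rho_1=\bar\rho$.

Put $w=1+c\Delta m$, so that $w^2=1$, and $D=cwX_m$. Then $D$ is a derivation of $A$
which raises degrees. Any two first partial derivatives of $m$ have product zero,
since $2(d-1)>d$. Hence $D(a)D(b)=0$ for all $a,b\in A$, and $\varphi=1+D$ is an
automorphism of the associative algebra $A$.

Define $\psi(a)=a+c\Delta(ma)+cm\Delta a$. Then $\psi$ commutes with $\Delta$, and
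$\psi(\rho)=\rho_1$. By \eqref{BV}, $\psi(a)=wa+cX_m(a)=w\varphi(a)$. Therefore
$\psi(a\rho)=\varphi(a)\rho_1$ for all $a$, and
$$\Delta\big(\varphi(a)\rho_1\big)=\psi\big(\Delta(a\rho)\big)
=\psi\big((\Delta_\rho a)\rho\big)=\varphi(\Delta_\rho a)\rho_1.$$
So $\Delta_{\rho_1}\varphi=\varphi\Delta_\rho$. It follows that $\varphi$ maps
$\LL(\rho)$ onto $\LL(\rho_1)$, and \eqref{exact} shows that it preserves the
bracket. This proves the claim.

(c) The difference $\rho'-\rho$ lies in $B$ and has no constant term. If it is
nonzero, its leading term has some degree $e\ge1$ and is a sum of elements
$c\Delta m$, with $m$ a monomial of degree $e+2$. The move in (b) changes $\rho$ by
$c\Delta m$ plus terms of degree $>e$. So finitely many moves raise $e$, and
eventually we reach $\rho'$.
\end{proof}

\section{Tori of maximal dimension}

In this section $L=\LL(\rho)$ and $\z=\{X_f\mid f\in Z(\rho)\}\subset\Der A$.
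By \eqref{der}, $\z$ commutes with $\Delta_\rho$.

\begin{lemm}\label{env}
The space $\z$ is a restricted subalgebra of $\Der A$ which acts faithfully on $L$.
Viewed as a subalgebra of $\Der L$, it contains $L_p$, and all its tori lie in
$L_p$.
\end{lemm}

\begin{proof}
(a) Let $m$ be a monomial, $v$ one of the variables $x_i,y_i$, and $v'$ the other
variable with the same index. Either $X_m(v)=0$, or $m=v'm'$ and $X_m(v)=m'$. In
the second case $X_m^2(v)=m'\partial_vm'$, which vanishes unless $m'=v$. Thus the
derivation $X_m^2$ is zero unless $m=z_i$, and $X_{z_i}^2=X_{z_i}$. Since
$(X+Y)^2=X^2+Y^2+[X,Y]$, the space of all $X_f$, $f\in A$, is closed under squaring.

Now let $f\in Z(\rho)$ and write $X_f^2=X_g$. Then $X_g$ commutes with
$\Delta_\rho$. By \eqref{der}, $\Delta_\rho g\in F\cap L=0$. So $X_g\in\z$, and $\z$
is restricted.

(b) By \eqref{exact}, $\z$ preserves $L$ and $[\z,\z]\subset\ad L$. As
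$V\subset\gr L$, no nonconstant element of $A$ commutes with $L$. So the action is
faithful, and $L_p$ is a restricted ideal of $\z$ with abelian quotient. We have
$Z(\rho)=L\oplus\rho S$, and for $f\in\rho S$ the operator $X_f$ raises degrees by
at least $n-2$. Thus $\z/L_p$ is abelian and spanned by $p$-nilpotent elements.
Every torus of $\z$ therefore has zero image in it.
\end{proof}

\begin{theo}\label{tori}
We have $TR(L)=n$. If $T$ is an $n$-dimensional torus of $L_p$, then $\cc_L(T)=0$,
and $L$ is the sum of $2^n-1$ root spaces of dimension $2^{n-1}$.
\end{theo}

\begin{proof}
(a) Let $T\subset\z$ be a torus of dimension $r$. It has a basis of toral elements,
so $A=\bigoplus_{\gamma\in\Gamma}A^\gamma$, where the $A^\gamma$ are the weight
spaces and $\Gamma\cong\F_2^r$. Choose weight vectors $a_1,\dots,a_{2n}$ whose linear
parts form a basis of $V$. They generate $A$ and $a_i^2\in F$. Hence the products
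$\prod_{i\in J}a_i$, $J\subset\{1,\dots,2n\}$, form a basis of $A$. The weights of
the $a_i$ span $\Gamma$, because $T$ acts faithfully. It follows that
$\dim A^\gamma=2^{2n-r}$ for all $\gamma\in\Gamma$.

(b) Each $A^\gamma$ is stable under $\Delta_\rho$, and
$L^\gamma=L\cap A^\gamma=\Delta_\rho(A^\gamma)$. By \eqref{exact}, $T$ acts trivially
on the homology $Z(\rho)/L$ of $\Delta_\rho$, which has dimension $2^n$. So all of
the homology has weight zero. Consequently,
$$2^{2n-r}=2^n+2\dim\cc_L(T),\qquad 2^{2n-r}=2\dim L^\gamma\quad(\gamma\ne0).$$
Thus $r\le n$, and the second assertion of the theorem follows.

(c) It remains to exhibit a torus of dimension $n$. Write $\bar\rho=\sum c_Is_I$.
By Proposition~\ref{gauge} we may rescale $\bar\rho$ and interchange $x_i$ with $y_i$
for some indices $i$. So we may assume that $c_{\{1,\dots,n\}}=1$. The element
$$\sum_Ic_I\prod_{i\in I}(1+x_i)\prod_{i\notin I}y_i$$
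has constant term $1$. It differs from $\bar\rho$ by monomials of degree $<n$ killed
by $\Delta$, and these lie in $B$. By Proposition~\ref{gauge} again, we may assume
that $\rho$ is this element.

Put $t_i=(1+x_i)y_i$. The derivations
$X_{t_i}=(1+x_i)\partial_{x_i}+y_i\partial_{y_i}$ span a torus of dimension $n$, and
$X_{t_i}(\rho)=\rho$. Hence
$$\Delta_\rho t_i=\Delta t_i+\rho\{\rho,t_i\}=1+\rho^2=0.$$
So this torus lies in $\z$, and by Lemma~\ref{env} it lies in $L_p$.
\end{proof}

\section{The associated graded algebra}

We now show that the filtration of $\LL(\rho)$ is determined by its Lie algebra
structure. Lemma~\ref{graded} will then allow us to recover the line $F\bar\rho$.
For $f\in A$ let $r(f)$ be the dimension of the image of $\{f,B\}$ in $\h$.

\begin{lemm}\label{rank}
If $0\ne f\in A_d$ and $1\le d\le2n-3$, then $r(f)>2n$.
\end{lemm}

\begin{proof}
(a) The set $\{f\in A_d\mid r(f)\le2n\}$ is a closed $\Sp(V)$-stable cone. If it is
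nonzero, Borel's fixed point theorem shows that it contains a line stable under the
standard Borel subgroup. So it suffices to treat an element $f$ spanning such a
line.

The weight of $f$ is dominant and has coordinates in $\{0,\pm1\}$. Hence
$f=x_1\cdots x_k\,e$, where $0\le k\le n$ and $e$ is a homogeneous polynomial in
$z_{k+1},\dots,z_n$. Consider the subgroup $\Sp_{2n-2k}$ acting on the last $n-k$
pairs of variables. Its Borel subgroup fixes $f$, so the whole subgroup fixes $f$.
In particular, $e$ is symmetric. We may therefore assume that $e$ is the elementary
symmetric polynomial $e_j(z_{k+1},\dots,z_n)$, where $d=k+2j$.

(b) The monomials of degree $\le3$ which are divisible by no $z_i$ lie in $B$ and
have pairwise distinct weights. Call such a monomial $b$ {\it good} if
$\{f,b\}\notin F$. It is enough to find more than $2n$ good monomials. Below, $u_l$
stands for either of $x_l,y_l$.

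If $i\le k<l$, then $y_iu_l$ is good. Indeed,
$$\{f,y_iu_l\}=y_ix_1\cdots x_k\{e,u_l\}+u_l\,\partial_{x_i}f.$$
The two summands cannot cancel, since only the first involves $y_i$. The first is
nonzero if $j\ge1$, and the second is nonzero if $j=0$.

Suppose $k\ge2$. Then the $y_i$ with $i\le k$ and the $y_iy_{i'}$ with $i<i'\le k$
are good as well. This gives $2k(n-k)+k(k+1)/2$ good monomials. This number is a
concave function of $k$, and its values $4n-5$ at $k=2$ and $n(n+1)/2$ at $k=n$ both
exceed $2n$.

Suppose $k=1$. We already have $2n-2$ good monomials. If $j\ge1$, the $u_l$ with
$l>1$ give $2n-2$ more. If $j=0$, the monomials $y_1u_2u_3$ give four more.

Suppose $k=0$. Then $1\le j\le n-2$. All $2n$ variables are good. So is
$x_1x_2x_3$, because
$$\{f,x_1x_2x_3\}=x_1x_2x_3\,e_{j-1}(z_4,\dots,z_n)\ne0.\qedhere$$
\end{proof}

\begin{prop}\label{filt}
Every isomorphism $\LL(\rho)\to\LL(\rho')$ preserves the filtrations.
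\end{prop}

\begin{proof}
Let $L=\LL(\rho)$ and $\theta=\Delta\zeta=e_{n-1}(z_1,\dots,z_n)$. By
Lemma~\ref{graded}, $L_{(2n-1)}=0$ and $L_{(2n-2)}=Fu$, where $u=\rho\theta$ has
leading term $\theta$.

Let $q\in B_2$. The element $\{\zeta,q\}\in A_{2n}$ is zero, since
$\int\{\zeta,q\}=0$. Hence $\{\theta,q\}=\Delta\{\zeta,q\}=0$. It follows that
$\{u,L_{(2)}\}\subset L_{(2n-1)}=0$. On the other hand, $\{\theta,x_1\}\ne0$ and
$\theta$ is $\Sp(V)$-invariant, so that $\{\theta,v\}\ne0$ for all nonzero $v\in V$.
Thus $\cc_L(u)=L_{(2)}$ and $\rk\ad u=2n$.

If $a\in L\setminus Fu$, then the leading term $f$ of $a$ has degree at most $2n-3$.
The space $\gr\{a,L\}$ contains the image of $\{f,B\}$ in $\h$. So $\rk\ad a>2n$ by
Lemma~\ref{rank}. We conclude that
$$Fu=\{a\in L\mid\rk\ad a\le2n\}.$$
This characterizes $Fu$ intrinsically, and with it $L_{(2)}=\cc_L(u)$. Finally, as
$V\subset\gr L$, we have
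$L_{(d+1)}=\{a\in L_{(d)}\mid\{a,L\}\subset L_{(d)}\}$ for all $d\ge2$.
\end{proof}

\begin{theo}\label{iso}
If $\LL(\rho)\cong\LL(\rho')$, then $F\bar\rho$ and $F\bar\rho'$ are conjugate under
$\Sp(V)$.
\end{theo}

\begin{proof}
By Proposition~\ref{filt} there is an isomorphism of graded Lie algebras
$\psi\colon\gr\LL(\rho)\to\gr\LL(\rho')$. Let $g\in\GL(V)$ be its restriction to $V$.
Since $\psi(B_2)=B_2$, the map $g$ normalizes the image of $B_2$ in
$\mathfrak{gl}(V)$. So the form $\{gv,gw\}$ on $V$ is $B_2$-invariant. By
Lemma~\ref{irr} and Schur's lemma it is a scalar multiple of $\{v,w\}$.

For $c\in F^*$, the map acting on $A_d$ as $c^{d-2}$ is an automorphism of $\h$ which
preserves all graded subspaces. Composing $\psi$ with a suitable one of these, we may
assume that $g\in\Sp(V)$.

Then $\psi'=g^{-1}\psi\colon\gr\LL(\rho)\to\h$ is a graded homomorphism which is the
identity on $V$. We show by induction on $d$ that it is the identity in degree $d$.
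If $f$ has degree $d\ge2$, then $\{\psi'f,v\}=\psi'\{f,v\}=\{f,v\}$ for all $v\in V$.
This forces $\psi'f=f$.

Hence $g(\gr\LL(\rho))=\gr\LL(\rho')$. In degree $n$ this reads
$g(B_n+F\bar\rho)=B_n+F\bar\rho'$, as required.
\end{proof}

\section{Trivectors}

In this section we embed the isomorphism problem for algebras into the problem of
describing the $\Sp(V)$-orbits on $\mathbb P(S)$.

Let $S_k\subset S$ be the span of the $s_I$ with $|I|=k$. Let $e_1,\dots,e_n$ be the
standard basis of $F^n$. We identify $S_k$ with $\bigwedge^kF^n$ by sending $s_I$ to
$\bigwedge_{i\in I}e_i$. The elements of $S_3$ then become alternating trilinear forms
on $E=(F^n)^*$. Two such forms are {\it equivalent} if they are conjugate under
$\GL(E)$. Proportional nonzero forms are equivalent, since $F$ is algebraically
closed.

\begin{lemm}\label{tri}
Let $\tau,\tau'\in S_3$ be nonzero. Suppose that the restriction of $\tau$ to every
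subspace of $E$ of codimension $\le6$ is nonzero. Then $F\tau$ and $F\tau'$ are
conjugate under $\Sp(V)$ if and only if $\tau$ and $\tau'$ are equivalent.
\end{lemm}

\begin{proof}
(a) Let $P=\GL_n\ltimes U$ be the stabilizer of $\langle y_1,\dots,y_n\rangle$ in
$\Sp(V)$. Here $\GL_n$ acts naturally on $\langle x_1,\dots,x_n\rangle$, and $U$ is the
unipotent radical. The decomposition $Z=B\oplus S$ is compatible with the degree in the
variables $x_i$. Hence $P$ preserves $S_{\le k}=\bigoplus_{j\le k}S_j$, and $U$ acts
trivially on $S_{\le k}/S_{\le k-1}$.

We claim that $a\in\GL_n$ acts on $S_k$ as $(\det a)^{-1}\bigwedge^ka^{(2)}$, where
$a^{(2)}$ is obtained by squaring the entries of $a$. This is clear for diagonal
matrices. An elementary matrix acts by $x_i\mapsto x_i+cx_j$, $y_j\mapsto y_j+cy_i$,
and fixes the other variables. It fixes $x_ix_j$, $y_iy_j$ and $y_ix_j$, and sends
$x_iy_j$ to
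$$x_iy_j+c^2y_ix_j+c\,\Delta(z_iz_j).$$
The last summand lies in $B$, and stays in $B$ after multiplication by the remaining
factors of $s_I$. The claim follows.

As $a\mapsto a^{(2)}$ is bijective, two forms in $S_3\setminus\{0\}$ are equivalent if
and only if they span $\GL_n$-conjugate lines. This gives one implication.

(b) For $D\subset\{1,\dots,n\}$ let $w_D\in\Sp(V)$ interchange $x_i$ and $y_i$ for all
$i\in D$. Then $w_Ds_I=s_{I\triangle D}$, where $\triangle$ is the symmetric
difference. The Bruhat decomposition gives $\Sp(V)=\bigcup_DPw_DP$.

Suppose $g\tau\in F\tau'$, and write $g=g_1w_Dg_2$ with $g_1,g_2\in P$. By (a), the
component $\tau_1$ of $g_2\tau$ in $S_3$ is equivalent to $\tau$. Moreover,
$w_Dg_2\tau\in Fg_1^{-1}\tau'\subset S_{\le3}$. So for every $s_I$ occurring in $\tau_1$
we have $|I\triangle D|\le3=|I|$, that is,
$$|D|\le2|I\cap D|\le6.$$
If $D\ne\emptyset$, then each such $I$ meets $D$. In that case $\tau_1$ vanishes on the
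annihilator of $\{e_i\mid i\in D\}$ in $E$, which has codimension $\le6$. This
contradicts our assumption on $\tau$. Hence $g\in P$, and (a) shows that $\tau$ and
$\tau'$ are equivalent.
\end{proof}

Let $R$ be an algebra of dimension $m\ge2$. Put
$$R_1=R_2=R,\quad R_3=R^*,\quad R_4=R_5=F,\quad E_0=\bigoplus_{i=1}^5R_i,$$
and $k=\dim E_0=3m+2$. For $1\le i\le5$ put
$$M_i=F^{k+i},\qquad G_i=M_i^*\oplus\Hom(R_i,M_i).$$
Let $G=\bigoplus_iG_i$. The space $E_0\oplus G$ has dimension $n=9m^2+36m+40$, and we
identify it with $E$. Define an alternating trilinear form $\tau_R$ on $E$ by the
following values on triples of distinct summands:
\begin{align*}
\tau_R(a,b,\gamma)&=\gamma(ab)&&\text{on }R_1\times R_2\times R_3,\\
\tau_R(a,\gamma,\lambda)&=\lambda\gamma(a)&&\text{on }R_1\times R_3\times R_4,\\
\tau_R(b,\gamma,\lambda)&=\lambda\gamma(b)&&\text{on }R_2\times R_3\times R_5,\\
\tau_R(r,\mu,h)&=\mu(h(r))&&\text{on }R_i\times M_i^*\times\Hom(R_i,M_i).
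\end{align*}
On all triples of summands which are not permutations of these, $\tau_R$ is zero. In
particular, $\tau_R(E_0,E_0,G)=\tau_R(G,G,G)=0$.

\begin{lemm}\label{gadget}
The restriction of $\tau_R$ to any subspace of codimension $\le6$ is nonzero. The forms
$\tau_R$ and $\tau_{R'}$ are equivalent if and only if $R\cong R'$.
\end{lemm}

\begin{proof}
(a) For $r=\sum r_i\in E_0$ let $\omega_r$ be the restriction of
$\tau_R(r,\cdot,\cdot)$ to $G$. It does not depend on the product of $R$, and
\begin{equation}\label{rk}
\rk\omega_r=2\sum_{i:\ r_i\ne0}(k+i).
\end{equation}
Let $v\in E$. If $v\notin G$, then the restriction of $\tau_R(v,\cdot,\cdot)$ to $G$ is
$\omega_r$ for some $r\ne0$. So $\tau_R(v,\cdot,\cdot)$ has rank at least $2k+2$. If
$v\in G$, then $\tau_R(v,\cdot,\cdot)$ vanishes on $G\times G$, so its rank is at most
$2k$.

A subspace $E'$ of codimension $\le6$ contains a nonzero $r\in E_0$, as $k\ge8$.
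Restriction to $E'$ lowers the rank of $\tau_R(r,\cdot,\cdot)$ by at most $12<2k+2$.
This proves the first assertion.

(b) Isomorphic algebras clearly give equivalent forms. Conversely, let $R$ and $R'$ be
two algebras on the same vector space, with products $ab$ and $a\circ b$. Suppose that
$\varphi\in\GL(E)$ satisfies
$$\tau_{R'}(\varphi u,\varphi v,\varphi w)=\tau_R(u,v,w)\qquad(u,v,w\in E).$$
By (a), $\varphi(G)=G$. For $r\in E_0$ write $\varphi(r)=\alpha(r)+g(r)$ with
$\alpha(r)\in E_0$ and $g(r)\in G$. Then $\alpha$ is invertible and
$\rk\omega_{\alpha(r)}=\rk\omega_r$. By \eqref{rk}, $\rk\omega_r=2(k+i)$ holds exactly
when $r\in R_i\setminus\{0\}$. So $\alpha$ restricts to an automorphism $\alpha_i$ of each
space $R_i$.

Let $r\in R_i$ and $r'\in R_j$, where $i\ne j$. Since $\tau_R(r,r',G)=0$, we have
$$\omega_{\alpha(r)}\big(g(r'),\cdot\,\big)+\omega_{\alpha(r')}\big(g(r),\cdot\,\big)=0
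\quad\text{on }G.$$
The first linear function vanishes on all $G_l$ with $l\ne i$, and the second on all $G_l$
with $l\ne j$. So both are zero. Expanding $\tau_{R'}(\varphi r,\varphi r',\varphi r'')$ we
now obtain
$$\tau_{R'}(\alpha r,\alpha r',\alpha r'')=\tau_R(r,r',r'')$$
whenever $r,r',r''$ lie in three different spaces $R_i$.

(c) The maps $\alpha_4,\alpha_5$ are nonzero scalars $c_4,c_5$. Define $\eta\in\GL(R)$ by
$(\alpha_3\gamma)(\eta a)=\gamma(a)$ for all $a\in R$, $\gamma\in R^*$. The last identity in
(b), applied to the first three lines of the definition of $\tau_R$, gives
$$\alpha_1(a)\circ\alpha_2(b)=\eta(ab),\qquad c_4\alpha_1=\eta,\qquad c_5\alpha_2=\eta.$$
Hence $(c_4c_5)^{-1}\eta$ is an isomorphism $R\to R'$.
\end{proof}

\section{Classification results}

\begin{proof}[Proof of Theorem~\ref{main}]
By \eqref{ident}, $L(s)\cong\LL(1+s)$. Part (i) follows from Lemma~\ref{hom} and
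Theorem~\ref{simple}, and part (ii) from Theorem~\ref{tori}. Part (iii) follows from
Proposition~\ref{gauge} and Theorem~\ref{iso}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{wild}]
Take $s_R=\tau_R\in S_3$, and combine Theorem~\ref{main}(iii) with Lemmas~\ref{tri} and
\ref{gadget}. The form $\tau_R$ is an affine-linear function of the product of $R$, and
\eqref{bracket} is affine-linear in $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{count}]
(i) By Rosenlicht's theorem \cite{Ro}, an irreducible variety with an action of an
algebraic group has a dense open invariant subset admitting a geometric quotient. We apply
this to $\mathbb P(S)$. As $\dim\mathbb P(S)=2^n-1$ and $\dim\Sp(V)=n(2n+1)$, the quotient
has dimension at least $\kappa$. Now use Theorem~\ref{main}.

(ii) If the coordinates of $s$ lie in $\F_q$, then $L(s)$ is defined over $\F_q$. The space
$\mathbb P(S)$ has more than $q^{2^n-1}$ rational points, and
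$|\Sp_{2n}(\F_q)|<q^{n(2n+1)}$. So it suffices to show that each $\Sp(V)$-orbit contains at
most $|\Sp_{2n}(\F_q)|$ rational points. We recall the standard argument.

Let $\ell$ be a rational point. Suppose that its orbit has $\nu$ rational points and that its
stabilizer $K$ has $c$ components. Let $\sigma$ be the $q$-th power Frobenius map of
$\Sp(V)$, and put $\lambda(g)=g^{-1}\sigma(g)$. The point $g\ell$ is rational if and only if
$\lambda(g)\in K$. Hence $\lambda^{-1}(K)$ is a union of $\nu$ cosets of $K$, and so has
$\nu c$ disjoint irreducible components of dimension $\dim K$. The fibres of $\lambda$ have
at most $|\Sp_{2n}(\F_q)|$ elements. Therefore each of these components dominates a
component of $K$, and at most $|\Sp_{2n}(\F_q)|$ of them dominate the same one. Thus
$\nu\le|\Sp_{2n}(\F_q)|$.
\end{proof}

\begin{rem}\label{pairs}
Theorem~\ref{wild} covers the usual test problem for wildness. Given endomorphisms $X,Y$ of
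a space $W$, define a product on $R=Fa\oplus Fb\oplus W$ by
$$aa=ab=a,\quad ba=0,\quad bb=b,\quad aw=Xw,\quad bw=Yw,\quad WR=0.$$
The ideal $W$ is the left annihilator of $R$. The only nonzero idempotents of $R/W$ are $a$
and $b$, and no automorphism interchanges them. Hence two such algebras are isomorphic
exactly when the pairs $(X,Y)$ are simultaneously similar.
\end{rem}

\begin{rem}
Let $L=L(s)$, $s\ne0$. Every nonzero ideal of $L_p$ contains $L$, and $[L_p,L_p]=L$. So $L_p$
has no restricted ideals other than $0$ and $L_p$, and it determines $L$. The classification
of restricted Lie algebras of characteristic $2$ which are simple in the restricted sense is
therefore wild as well.
\end{rem}

\begin{rem}\label{open}
Our results leave three questions open. The construction depends on $p=2$ and gives no
information for $p=3$, which is now the only characteristic where the problem is neither
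solved nor known to be wild. By Theorem~\ref{main}(ii) the algebras $L(s)$ are not
restricted, so we obtain nothing on Lie algebras of characteristic $2$ that are both simple
and restricted. Finally, we do not know whether the order of growth $\sqrt N$ in
Theorem~\ref{count} is the largest possible.
\end{rem}

\begin{thebibliography}{BGLLS}

\bibitem[BGLLS]{BGLLS} S.~Bouarroudj, P.~Grozman, A.~Lebedev, D.~Leites and
I.~Shchepochkina, {\it Simple vectorial Lie algebras in characteristic $2$ and their
superizations}, SIGMA {\bf 16} (2020), 089.

\bibitem[BLLS]{BLLS} S.~Bouarroudj, A.~Lebedev, D.~Leites and I.~Shchepochkina,
{\it Lie algebra deformations in characteristic $2$}, arXiv:1301.2781.

\bibitem[CK]{CK} S.-J.~Cheng and V.G.~Kac, {\it Generalized Spencer cohomology and
filtered deformations of $\mathbb Z$-graded Lie superalgebras}, arXiv:math/9805039.

\bibitem[CSS]{CSS} D.~Cushing, G.W.~Stagg and D.I.~Stewart, {\it A Prolog assisted search
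for new simple Lie algebras}, arXiv:2207.01094.

\bibitem[FGS]{FGS} V.~Futorny, J.A.~Grochow and V.V.~Sergeichuk, {\it Wildness for
tensors}, Linear Algebra Appl. {\bf 566} (2019), 212--244.

\bibitem[Go]{Gow} R.~Gow, {\it Contraction of exterior powers in characteristic $2$ and the
spin module}, Geom. Dedicata {\bf 64} (1997), 283--295.

\bibitem[GZ]{GZ} A.~Grishkov and P.~Zusmanovich, {\it Deformations of current Lie algebras.
I. Small algebras in characteristic $2$}, J. Algebra {\bf 473} (2017), 513--544.

\bibitem[GQT]{GQT} J.A.~Grochow, Y.~Qiao and G.~Tang, {\it Average-case algorithms for
testing isomorphism of polynomials, algebras, and multilinear forms}, arXiv:2012.01085.

\bibitem[Kh]{Kh} H.M.~Khudaverdian, {\it Semidensities on odd symplectic supermanifolds},
Comm. Math. Phys. {\bf 247} (2004), 353--390.

\bibitem[KKC]{KKC} A.V.~Kondrateva, M.I.~Kuznetsov and N.G.~Chebochko,
{\it Non-alternating Hamiltonian Lie algebras in characteristic $2$. I}, arXiv:1812.11213.

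\bibitem[Le]{Le} A.~Lebedev, {\it Analogs of the orthogonal, Hamiltonian, Poisson, and
contact Lie superalgebras in characteristic $2$}, J. Nonlinear Math. Phys. {\bf 17} (2010),
suppl.~1, 217--251.

\bibitem[LS]{LS} D.~Leites and I.~Shchepochkina, {\it The classification of simple complex
Lie superalgebras of polynomial vector fields and their deformations}, arXiv:2406.16760.

\bibitem[PS5]{PS5} A.~Premet and H.~Strade, {\it Simple Lie algebras of small characteristic
V. The non-Melikian case}, J. Algebra {\bf 314} (2007), 664--692.

\bibitem[PS6]{PS6} A.~Premet and H.~Strade, {\it Simple Lie algebras of small characteristic
VI. Completion of the classification}, J. Algebra {\bf 320} (2008), 3559--3604.

\bibitem[Ro]{Ro} M.~Rosenlicht, {\it A remark on quotient spaces}, An. Acad. Brasil.
Ci\^enc. {\bf 35} (1963), 487--489.

\bibitem[Sk]{Sk} S.M.~Skryabin, {\it The normal shapes of the symplectic and contact forms
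over algebras of divided powers}, arXiv:1906.11496.

\bibitem[WK]{WK} B.Ju.~Weisfeiler and V.G.~Kac, {\it Exponentials in Lie algebras of
characteristic $p$}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 35} (1971), 762--788.

\end{thebibliography}
\end{document}
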